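\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Bs}{B_{\mathrm{sing}}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\grad}{\operatorname{grad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title{Special Lagrangian fibrations of log Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

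\begin{document}

\begin{abstract}
We study the Tian-Yau metric on $X=Y\setminus D$, where $Y$ is a threefold and $D$ is a smooth anticanonical $K3$ surface. If $Y$ is Fano, we prove that $X$ is fibered by special Lagrangian tori outside a set of finite volume. We then show that the global fibration theorem of Collins-Jacob-Lin for surfaces fails in dimension three. For almost every quartic surface $D$, any special Lagrangian fibration of $\PP^3\setminus D$ has a discriminant of codimension one, as predicted by Joyce, and none is smooth. The same holds for certain quintic threefolds and fibrations in the SYZ class. We also give asymptotically cylindrical examples with no special Lagrangian fibration, smooth or not.
\end{abstract}

\maketitle

\section{Introduction}

Strominger, Yau and Zaslow \cite{SYZ} proposed that a Calabi-Yau manifold should be fibered by special Lagrangian tori, and that its mirror should be obtained by dualizing the fibers. Auroux \cite{Au1,Au2} carried this proposal over to the complement $X=Y\setminus D$ of an anticanonical divisor. For smooth $D$, Tian and Yau \cite{TY} found complete Ricci-flat metrics on $X$ in two situations:
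\begin{itemize}
\item[(I)] $Y$ is Fano.
\item[(II)] $D$ is a fiber of a map from $Y$ to a curve. Here the metric depends on the choice of a K\"ahler class on $Y$.
\end{itemize}

Collins, Jacob and Lin \cite{CJL} proved that if $D$ contains a smooth special Lagrangian $N$, then $X$ contains countably many disjoint special Lagrangians diffeomorphic to $N\times S^1$. In dimension two they went much further and produced a smooth special Lagrangian fibration of all of $X$. That case has since been refined in \cite{CJL2,HSVZ2}. The argument depends on hyper-K\"ahler rotation, and we know of no fibration result for these metrics in higher dimension. For compact manifolds, Li \cite{Li} and Zhang \cite{Zh} constructed fibrations on regions of collapsing Calabi-Yau manifolds, and Chiu-Lin \cite{ChL} constructed special Lagrangians in $K3$-fibered threefolds.

Dimension three is expected to be different. Gross \cite{Gr} showed that a smooth special Lagrangian fibration has a discriminant of codimension at least two. Joyce \cite{Jo} built $U(1)$-invariant examples in $\C^3$ whose discriminants are ribbons. He argued, without a proof, that generic fibrations behave in this way and so are not smooth. Yuan \cite{Yu} recently found a K\"ahler form on $(\C^*)^2$ with no special Lagrangian fibration, but that form is neither complete nor Ricci-flat.

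In this paper $Y$ has dimension three and $D$ is a $K3$ surface, as is automatic in Type I. We use the definition of Gross and Joyce, with the base required to be a manifold and the fibers required to vary continuously.

\begin{defn}\label{def:fib}
A \emph{special Lagrangian fibration} of a connected Calabi-Yau threefold $U$ is a proper continuous surjection $f:U\to B$ onto a topological $3$-manifold with the following properties. Each fiber is connected and is the support of a special Lagrangian integral cycle $F_b$. The cycles $F_b$ depend weakly continuously on $b$. For a dense set of $b$, the cycle $F_b$ is a smooth embedded torus of multiplicity one. The remaining $b$ form the \emph{discriminant} $\Bs$, which is closed by Allard's theorem. The fibration is \emph{smooth} if $B$ and $f$ are $C^\infty$.
\end{defn}

Let $\omega_D$ be the Ricci-flat form on $D$ to which the metric is asymptotic, and put
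\[
\Lambda=\{\gamma\in H^2(D,\Z):\gamma\cdot[\omega_D]=0\}.
\]
Our first theorem replaces the countable family of \cite{CJL} by a fibration of nearly all of $X$. In the Fano case it needs no hypothesis.

\begin{thm}\label{thm:A}
Let $(Y,D)$ be of Type I or II.
\begin{enumerate}
\item Suppose $\Lambda$ contains a class $\gamma\neq0$ with $\gamma^2=0$. Then there is an open set $X^\circ\subset X$ with $\operatorname{Vol}(X\setminus X^\circ)<\infty$, and a smooth proper submersion defined on $X^\circ$ whose fibers are special Lagrangian tori. In Type I such a class always exists, and a dense set of phases occurs.
\item Suppose $\Lambda$ contains no such class. Then neither $X$ nor the complement of any compact subset admits a special Lagrangian fibration. This happens for some pairs of Type II.
\end{enumerate}
\end{thm}

Note that $X$ has infinite volume. The proof of (2) shows that the fibers of \emph{any} fibration converge at infinity to circle bundles over special Lagrangian cycles in $D$. This is an asymptotic form of \cite[Conjecture 5.1]{Au2}; see Proposition~\ref{prop:inf}.

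One would like to fill in the missing set in (1) and obtain a smooth fibration of $X$, as in dimension two. Our main theorem says that in general this cannot be done, by this or any other construction. We call a polarized $K3$ surface \emph{generic} if its period point avoids the set of measure zero in Corollary~\ref{cor:gen}.

\begin{thm}\label{thm:B}
Let $Y$ be a Fano threefold, $D\in|-K_Y|$ a smooth divisor and $L=-K_Y|_D$. Suppose that $(D,L)$ is generic and that the sequence
\begin{equation}\label{eq:normal}
0\to T_D\to T_Y|_D\to L\to0
\end{equation}
does not split. Let $f$ be any special Lagrangian fibration of $X$, or of the complement of a compact subset. Then $\Bs$ disconnects some connected open subset of $B$. In particular $\Bs$ has topological dimension two. Moreover, $f$ is not smooth.
\end{thm}

For a smooth cubic curve $D$, the complement $\PP^2\setminus D$ has a smooth fibration with three singular fibers \cite{CJL}. In contrast:

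\begin{cor}\label{cor:P3}
For almost every quartic surface $D$, the Tian-Yau metric on $\PP^3\setminus D$ admits no smooth special Lagrangian fibration.
\end{cor}

The obstruction is stable under perturbation, so it also applies to compact manifolds. Consider the quintics
\[
X_\lambda=\{x_0f_4+\lambda f_5=0\}\subset\PP^4
\]
with their Ricci-flat metrics and residue forms $\Omega_\lambda$. Assume that $\{f_4=0\}$, $D=\{x_0=f_4=0\}$ and $D\cap\{f_5=0\}$ are smooth complete intersections, and that $X_\lambda$ is smooth for small $\lambda\ne0$.

\begin{cor}\label{cor:quintic}
Suppose that $D$ is generic. For every $V$ there is $\lambda_0>0$ with the following property. If $0<|\lambda|<\lambda_0$, then every special Lagrangian fibration of $X_\lambda$ with $|\int_{F_b}\Omega_\lambda|\le V$ has a discriminant of dimension two and is not smooth.
\end{cor}

When $f_4$ is close to $x_1x_2x_3x_4$, the torus $\{x_0=0,\ |x_1|=\dots=|x_4|\}$ deforms into $X_\lambda$ and has bounded period. It is the vanishing cycle at the large complex structure limit $x_0\cdots x_4=0$. So there are quintics arbitrarily near this limit with no smooth fibration in the SYZ class. To our knowledge these are the first proofs of Joyce's prediction for Ricci-flat metrics.

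\begin{rk}
We do not decide whether a Fano pair admits a global \emph{continuous} fibration. Theorem~\ref{thm:B} says what its discriminant would have to look like. We also do not know whether the theorem holds for every period point.
\end{rk}

The paper is organized as follows. In Section~\ref{sec:pert} we lift elliptic fibrations of $D$ to $X$, up to an exponentially small distance from the singular fibers. In Section~\ref{sec:inf} we show that, for generic $D$, every fibration of $X$ is asymptotic to such a lift. The rest of the paper concerns the nodal fibers. The lift of a nodal curve is an immersed $S^2\times S^1$, which in the model geometry crosses itself along a circle. Section~\ref{sec:nodal} shows that if this circle breaks up in the true metric, then the discriminant has codimension one. This is the mechanism suggested by Joyce's examples, but our proof uses no symmetry. In Section~\ref{sec:asym} we find the first term of the Tian-Yau metric which is not circle invariant. It is a harmonic form on $D$, and its value at the node can force the circle to break. In Section~\ref{sec:K3} we use the Gross-Wilson metrics to show that it does so at some node. Section~\ref{sec:app} completes the proofs.

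\section{Perturbation of special Lagrangians}\label{sec:pert}

\subsection{The model geometry}
In Type I the form $\omega_D$ lies in $2\pi c_1(L)$. In Type II it lies in the restriction of the chosen K\"ahler class. Let $\Omega_D$ be a holomorphic $2$-form with $(\Re\Omega_D)^2=\omega_D^2$. Let $I$ be the complex structure on $D$ with K\"ahler form $\Re\Omega_D$ and holomorphic form $\Omega_I=\omega_D-i\Im\Omega_D$. Special Lagrangian cycles of phase zero in $D$ are the same as effective divisors on $(D,I)$.

In Type I, give $L$ a Hermitian metric with curvature $-i\omega_D$, and let $Q$ be the unit circle bundle. Off the zero section put
\[
s=-\log|\cdot|^2,\quad \theta=\Im\del s,\quad z=s^{1/3},\quad t=\sqrt{2s/3},\quad \epsilon=\frac{2}{3t}.
\]
Then $d\theta=\omega_D$. In Type II, let $Q=D\times S^1$, let $\theta$ be the angular form, let $z=1$, and let $\epsilon$ be a constant. In both cases $z^{3/2}\epsilon$ is constant. The model structure on $Q\times(t_0,\infty)$ is
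\begin{gather*}
g_0=z(g_D+dt^2+\epsilon^2\theta^2),\qquad \omega_0=z(\omega_D+dt\wedge\epsilon\theta),\\
\Omega_0=z^{3/2}\,\Omega_D\wedge(\epsilon\theta-i\,dt).
\end{gather*}
We write $\cE$ for any tensor which, for some $c>0$, is $O(e^{-ct})$ together with each of its derivatives. Powers of $t$ are absorbed by $\cE$.

\begin{thm}[{\cite{TY,He}, \cite[Section 3]{HSVZ1}, \cite{HHN}}]\label{thm:TY}
The end of $X$ can be identified with $Q\times(t_0,\infty)$ so that the normalized Calabi-Yau structure is $(\omega,\Omega)=(\omega_0,\Omega_0)+\cE$. In Type I the identification is a tubular neighborhood map, with complex linear differential along $D$, and $\omega=i\del\dbar\Phi$ with $\Phi=\frac34s^{4/3}+\cE$.
\end{thm}

We multiply $\Omega$ and $\Omega_D$ by a common unit constant whenever necessary, so that the special Lagrangians under discussion have phase zero.

Suppose $Q$ is trivialized over $O\subset D$, with angle $x$. Given a height $\tau$, divide the metric by $z(\tau)$, translate $t$ by $\tau$, put $\xi=\epsilon(\tau)x$, and pass to the cover on which $\xi\in\R$. We call this the \emph{$\tau$-picture}. As $\tau\to\infty$ it converges smoothly to the product $O\times\R^2$, with forms $\omega_D+dt\wedge d\xi$ and $\Omega_D\wedge(d\xi-i\,dt)$. In Type I, changes of trivialization tend to the identity. So in both types these limits fit together to give $D\times\R^2$.

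\subsection{Transplantation}
If $N$ is a compact connected immersed special Lagrangian in $D$, then $M_\tau=Q|_N\times\{\tau\}$ is special Lagrangian in the model. Part (1) below is essentially \cite[Theorem 1.1]{CJL}. We use McLean's equation \cite{McL} in place of the mean curvature flow, since we need to control the dependence on parameters.

\begin{prop}\label{prop:lift}
\begin{enumerate}
\item For large $\tau$ there are immersed special Lagrangians $\tM_\tau\subset X$ which depend smoothly on $\tau$ and differ from $M_\tau$ by $\cE$.
\item Let $\pi:(D,I)\to\PP^1$ be an elliptic fibration, and let $\mathrm{d}(y)$ be the distance from $\pi(y)$ to the critical values. There are $c>2\sigma>0$, $t_1$, and a smooth map
\[
\Psi:\mathcal{R}(\sigma)=\{t>t_1,\ \mathrm{d}>e^{-\sigma t}\}\longrightarrow X
\]
which is within $e^{-ct}$ of the identity in $C^1$, and which sends each fiber of $(\pi,t)$ to a special Lagrangian.
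\end{enumerate}
\end{prop}

\begin{proof}
Integrating in $t$ from infinity gives $\omega-\omega_0=d\cE$ and $\Omega-\Omega_0=d\cE$. By Moser's argument we may change the identification by $\cE$ and assume that $\omega=\omega_0$.

Let $M$ be one of the model special Lagrangians, at height $\tau$. Put $K=\tau$ in case (1) and $K=\tau(1+1/\mathrm{d})$ in case (2). Call a quantity \emph{tame} if it is bounded by $CK^A$, with constants depending only on the number of derivatives involved. In case (2), $|d\pi|^{-1}$ is tame by the \L ojasiewicz inequality. So in both cases $M$ has tame second fundamental form, with derivatives, and tame inverse injectivity radius. Its volume is constant, so it is covered by a tame number of coordinate balls. Chaining the Poincar\'e inequalities of these balls shows that $1/\lambda_1(M)$ is tame. By Schauder theory, $\Delta_M^{-1}:C^{k,\alpha}\to C^{k+2,\alpha}$ is tame on functions of mean zero.

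Moser's argument, applied to the normal exponential map, gives a Weinstein neighborhood of $M$ whose inverse radius is tame. Its derivatives are tame, including those in the parameters $\tau$ and $\pi(N)$. Let $\mathcal{F}(u)$ be the restriction of $\Im\Omega$ to the graph of $du$, divided by the volume form of $M$. It has mean zero because $\Omega-\Omega_0$ is exact. Write $\mathcal{F}=\mathcal{F}_0+\mathcal{F}_1$, where $\mathcal{F}_0$ comes from $\Omega_0$. For every value of the parameters,
\[
\mathcal{F}_0(0)=0,\qquad D\mathcal{F}_0(0)=\pm\Delta_M .
\]
The derivatives of $\mathcal{F}_0$ are tame. The map $\mathcal{F}_1$ and its derivatives are bounded by tame multiples of $e^{-c\tau}$.

If $K\le e^{2\sigma\tau}$ with $\sigma$ small, the contraction mapping theorem gives a unique small solution $u$ of mean zero. It is smooth in the parameters. Both $u$ and its first parameter derivatives are bounded by tame multiples of $e^{-c\tau}$. This proves (1). For (2), let $\Psi$ send $q\in M$ to $du(q)$, and decrease $c$.
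\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Choose the phase so that $\gamma\cdot\Im\Omega_D=0$. Then $\gamma$ is an isotropic class in the N\'eron-Severi group $NS(D,I)$. Hence $(D,I)$ has an elliptic fibration $\pi$ \cite[Chapters 2 and 17]{Huy}. Apply Proposition~\ref{prop:lift}(2), with $t_1$ large.

Consider the region $\mathcal{R}(\sigma/2)\cap\{t>t_1+1\}$. Two of its points with the same image under $\Psi$ are at distance $O(e^{-ct})$. They therefore lie in a convex coordinate ball in $\mathcal{R}(\sigma)$, on which $\Psi$ is injective. So $\Psi$ embeds the region, and we let $X^\circ$ be the image. By the inverse function theorem, $X^\circ$ contains $\mathcal{R}(\sigma/4)\cap\{t>t_1+2\}$. The set $\{\mathrm{d}\le r\}\subset D$ has volume $O(r^a)$ for some $a>0$, and the volume density of $g_0$ is polynomial in $t$. Thus $X\setminus X^\circ$ has finite volume. The submersion is $(\pi,t)\circ\Psi^{-1}$. Its fibers are circle bundles over elliptic curves, and they are trivial because the curves are Lagrangian.

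In Type I the lattice $\Lambda$ has signature $(2,19)$. By Meyer's theorem it contains isotropic vectors, so their directions are dense in the real null cone. Pairing with $\Omega_D$ maps the non-zero null vectors onto $\C^*$. Hence the phases are dense.
\end{proof}

\section{Special Lagrangian fibrations near infinity}\label{sec:inf}

We freely use the standard theory of calibrated cycles \cite{Fed,Si}. In particular, weak convergence implies convergence as varifolds and Hausdorff convergence of supports. By Allard's theorem the convergence is smooth wherever the limit is smooth of multiplicity one. We begin with a splitting lemma.

\begin{lem}\label{lem:split}
Let $F$ be a special Lagrangian cycle in $D\times\R^2$ or $\C^2\times\R^2$ such that $dt$ vanishes on almost every tangent plane. Then $F$ is a locally finite sum $\sum N_k\times\{t_k\}\times\R$, where the $N_k$ are $I$-holomorphic cycles.
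\end{lem}

\begin{proof}
The tangent planes are Lagrangian and orthogonal to $\del_t$, so they contain $\del_\xi$. By the homotopy formula $F$ is invariant under translation in $\xi$. It is therefore the product of $\R$ with a $2$-cycle calibrated by $\Re\Omega_D$. Since $dt$ vanishes on this cycle, its restriction to any set $\{t<c\}$ is again a cycle. By monotonicity, only locally finitely many levels occur. The part in each level is calibrated by the K\"ahler form of $I$, so it is holomorphic.
\end{proof}

\begin{lem}\label{lem:cpt}
Let $F_j$ be compact connected special Lagrangian cycles of volume at most $V$, passing through points of height $t_j\to\infty$. Then $|t-t_j|\le C(V)$ on $F_j$. In the $t_j$-pictures, a subsequence converges to $N\times\{0\}\times\R$, where $N$ is a non-zero connected effective divisor on $(D,I)$.
\end{lem}

In this situation we say that $F_j$ \emph{converges to} $N$.

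\begin{proof}
In a $\tau$-picture, monotonicity gives a definite mass in a ball of fixed size about any point of $F_j$. One period accounts for a fraction at least $c\epsilon$ of this mass. So $F_j$ has volume at least $cz^{3/2}\epsilon=c'$ near each large height that it reaches. This bounds $|t-t_j|$. The same scaling bounds the local mass in the $t_j$-picture, so a subsequence converges.

Let $m$ be the moment map of the model circle action, so $m=z$ in Type I and $m=\epsilon t$ in Type II. The action preserves $g_0,\omega_0,\Omega_0$. Hence the model Hessian of $m$ is Hermitian and trace-free, and its trace on any Lagrangian plane vanishes. It follows that $\Delta_{F_j}m=O(e^{-ct_j})$. Integration by parts gives $\int_{F_j}|\nabla^{F_j}m|^2=O(e^{-ct_j})$, with a smaller $c$. So Lemma~\ref{lem:split} applies to the limit. Since the $F_j$ are connected, only one level occurs and $N$ is connected.
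\end{proof}

\begin{prop}\label{prop:inf}
Let $f$ be a special Lagrangian fibration of the complement of a compact set in $X$. Consider the limits $N$ of sequences of fibers going to infinity.
\begin{enumerate}
\item These limits cover $D$. They all have the same class $\gamma\in\Lambda\setminus\{0\}$, and $\gamma^2=0$.
\item If $NS(D,I)$ has rank one, then $(D,I)$ has an elliptic fibration $\pi$ of fiber class $\gamma$. The limits are the fibers of $\pi$, with multiplicity one.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A weakly continuous family of integral cycles has constant real homology class. So the fibers have constant volume, and Lemma~\ref{lem:cpt} applies. Taking fibers through points above a given $y\in D$ shows that the limits cover $D$. The distant fibers have a common class $[F]\in H_3(Q,\R)$. The group $H^3(Q,\R)$ is spanned by the forms $\theta\wedge\alpha$, where $\alpha$ is harmonic on $D$ and $d\theta\wedge\alpha=0$. If $F_j$ converges to $N$, then
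\[
\int_{F_j}\theta\wedge\alpha\longrightarrow2\pi\int_N\alpha .
\]
Together with $\int_N\omega_D=0$, this determines $\gamma=[N]$. It also shows that $[F]$ is the preimage of $\gamma$ in $Q$.

Let $O$ be a small neighborhood retracting onto the support of $N$. Every component of $N$ is Lagrangian, so $Q$ is trivial over $O$. For large $j$, let $\Sigma$ be a generic slice of $F_j$ by $\{x=\text{const}\}$. For every closed $2$-form $\alpha$ on $D$,
\[
\int_\Sigma\alpha=\pm\frac1{2\pi}\int_{F_j}dx\wedge\alpha\longrightarrow\pm\int_N\alpha .
\]
So $\Sigma$, suitably oriented, projects to the class $\gamma$.

Take a vertical segment over a point outside $\overline O$, running from height $t_j-C_1$ to height $t_j+C_1$, with $C_1$ large. The fibers through this segment differ from $F_j$, so they are disjoint from it. Hence the first and last of them together bound a $4$-chain $W$ in the end which misses $\Sigma$. These two fibers lie on opposite sides of a slab containing $\Sigma$. Therefore $W\cdot\Sigma$ is, up to sign, the intersection number $[F]\cdot[\Sigma]$ in $Q$. That number is $\gamma^2$, so $\gamma^2=0$.

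(2) Write $\gamma=m\gamma_0$ with $\gamma_0$ primitive and $m\ge1$. Then $\gamma_0$ is the class of an elliptic fibration $\pi$. Its fibers are reduced and irreducible, and they are the only curves on $(D,I)$. By connectedness, each limit is $m$ times a fiber. We must show that $m=1$.

Identify a disc of regular values of $\pi$ with $\{|\zeta|<3\}\subset\C$, and put $\Pi=(\pi,t-t_j)$, with values in $\R^3$. For large $j$, the map $\Pi$ oscillates by at most $1/10$ on every fiber that meets $\{|\Pi|\le2\}$. For such a fiber let $\overline\Pi(b)$ be the mean of $\Pi$ over $F_b$. This is continuous in $b$. Put $B''=\{|\overline\Pi|<1\}$ and $U''=f^{-1}(B'')$.

The zeros of the linear homotopy from $\Pi$ to $\overline\Pi\circ f$ stay in a compact subset of $U''$. So the class in $H^3_c(U'',\Z)$ dual to the torus $\Pi^{-1}(0)$ is pulled back from $H^3_c(B'',\Z)$. The latter group is generated by classes supported at single points $b\notin\Bs$. The pullback of such a class is dual to an integer multiple of $[F_b]$. Thus $[\Pi^{-1}(0)]$ is an integer combination of the classes $[F_b]$. But it generates $H_3(\{|\Pi|<3\},\Z)=\Z$, and each $[F_b]$ is $m$ times this generator. Hence $m=1$.
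\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
The first claim follows from Proposition~\ref{prop:inf}(1). For an example, take a $K3$ surface $S$ with a non-symplectic involution whose invariant lattice has rank $20$. Let $Y$ be the blow-up of $(S\times\PP^1)/\Z_2$ along its singular curves. This is one of the building blocks of Kovalev-Lee \cite{KL}. It is projective with $h^{2,0}(Y)=0$, and it fibers over $\PP^1$ with anticanonical general fiber $D\cong S$.

The image of $H^2(Y,\R)$ in $H^2(D,\R)$ is $NS(S)\otimes\R$. So for a K\"ahler class outside countably many hyperplanes, $\Lambda$ is the transcendental lattice of $S$. This lattice is positive definite of rank two.
\end{proof}

The corresponding lattice obstruction to Lagrangian tori in $K3$ surfaces appears in \cite{SS}.

\section{Special Lagrangians near a nodal fiber}\label{sec:nodal}

From now on $(Y,D)$ is of Type I. Let $\pi:(D,I)\to\PP^1$ be an elliptic fibration. Let $N$ be a fiber of type $I_1$, with node $p$ and tangent lines $P_1,P_2\subset T_pD$. Let $O$ be the preimage of a small disc about $\pi(N)$. Fix a trivialization of $Q$ over $O$, with angle $x$.

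Apply Proposition~\ref{prop:lift}(1) to the normalization $S^2\to N$. In the $\tau$-picture, $\tM_\tau$ is an immersion of $S^2\times\R$ with period $2\pi\epsilon\to0$. It converges smoothly to $N\times\{0\}\times\R$. Since $P_1$ and $P_2$ are transverse, for each $\xi$ there is a unique pair of points $\ell_1(\xi),\ell_2(\xi)$ over a neighborhood of $p$, one on each sheet, which have coordinate $\xi$ and the same projection to $D$. Define the \emph{gap}
\[
G(\tau)=\max_\xi|t(\ell_2(\xi))-t(\ell_1(\xi))|.
\]
Thus $G(\tau)=0$ exactly when the two sheets meet along a circle.

Say that a cycle lying over $O$ has a \emph{regular slice} if, for some $x_0$, it is smooth of multiplicity one and transverse to $\{x=x_0\}$ at all its points with $x=x_0$. The model $Q|_N\times\{\tau\}$ has no regular slice. The key result of this section is the following.

\begin{prop}\label{prop:slice}
Suppose that $G(\tau)>0$ for all large $\tau$. If $F_j$ converges to $N$ with multiplicity one, then $F_j$ has a regular slice for all large $j$.
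\end{prop}

We first prove a decay estimate. Let $r$ be the intrinsic distance on $\tM_\tau$ to $\ell_1\cup\ell_2$, in the $\tau$-picture. Fix a point $q_*\in S^2\times\R$ which does not lie over $p$. Call a periodic normal field $v$ on $\{r\ge\rho\}\subset\tM_\tau$ \emph{admissible} if its graph is special Lagrangian and
\[
r^{-1}|v|+|\nabla v|\le\beta,\qquad v(q_*)\perp\del_t .
\]

\begin{lem}\label{lem:decay}
There are $\beta>0$ and $C$ such that, for $\tau$ large and $\rho$ small, every admissible $v$ satisfies $|v|\le C\rho^{3/2}r^{-1/2}$.
\end{lem}

\begin{proof}
By McLean's linearization, the $1$-form $\alpha=\iota_v\omega$ satisfies
\[
|d\alpha|+|d^*\alpha|\le C(|\alpha|+|\nabla\alpha|)^2\le C\beta(|\alpha|+|\nabla\alpha|).
\]
Suppose the lemma fails along a sequence with $\beta_j\to0$, $\tau_j\to\infty$ and $\rho_j\to0$. Let $r^{1/2}|\alpha_j|$ attain its maximum at $q_j$, and put $r_j=r(q_j)$. Since $|v|\le r$, we have $r_j/\rho_j\to\infty$. Rescale distances by $r_j$, and normalize $\alpha_j$ to have norm one at $q_j$. By interior $W^{1,p}$ estimates, a subsequence converges locally uniformly to a non-zero closed and coclosed form $\alpha$ with $|\alpha|\le Cr^{-1/2}$.

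The set $\{r=0\}$ has codimension two. A cutoff at radius $\rho$ changes the weak form of the equations by $O(\rho^{1/2})$. So $\alpha$ extends smoothly across this set.

If $r_j\to0$, then $\alpha$ lives on $\R^3$. Its components are bounded harmonic functions which tend to zero as $r\to\infty$, so $\alpha=0$. Otherwise $\alpha$ lives on $S^2\times\R$. It is translation invariant, because the periods tend to zero. As $H^1(S^2)=0$, it is a constant multiple of $d\xi$. The condition at $q_*$ then gives $\alpha=0$. Both cases are contradictions.
\end{proof}

We fix $\beta$ as in the lemma, and small compared with the angle between $P_1$ and $P_2$.

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
It suffices to prove the claim along a subsequence of any given sequence. Away from $\{p\}\times\R^2$, the convergence of $F_j$ is smooth. By the intermediate value theorem we can choose $\tau_j=t_j+o(1)$ so that the normal field describing $F_j$ over $\tM_{\tau_j}$ is orthogonal to $\del_t$ at $q_*$. Let $\rho_j$ be the infimum of those $\rho$ for which some admissible field on $\{r\ge\rho\}$ has its graph in the support of $F_j$. Then $\rho_j\to0$. Put
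\[
\sigma_j=\max\{\rho_j,G(\tau_j)\}>0 .
\]
By Lemma~\ref{lem:decay}, there is such a field $v_j$ on $\{r\ge2\sigma_j\}$, and
\begin{equation}\label{eq:vj}
|v_j|\le C\sigma_j^{3/2}r^{-1/2}.
\end{equation}

By a \emph{blow-up} we mean a limit in $\C^2\times\R^2$ of the $F_j$, centered at points of $\ell_1$ and rescaled by lengths $d_j\to0$. The cycle $N\times\{0\}\times\R$ has density two along its singular line. So by monotonicity every blow-up has mass ratios at most two.

If $d_j/\sigma_j\to\infty$, then by \eqref{eq:vj} the blow-up contains both planes $P_i\times\{0\}\times\R$. By the mass bound it equals their sum. Allard's theorem now gives a constant $K$ such that, for large $j$,
\begin{equation}\label{eq:outer}
\text{$F_j$ is the graph of $v_j$ outside the $K\sigma_j$-neighborhood of $\ell_1$,}
\end{equation}
with multiplicity one. Indeed, otherwise there would be exceptional points at distances $d_j\gg\sigma_j$ from $\ell_1$. If $d_j\to0$ we blow up at that scale, and if not we use the original convergence. Either way, $F_j$ is a single smooth sheet near those points, and this sheet must be the graph of $v_j$.

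On the graph, $F_j$ is transverse to every slice, since $\beta$ is small. So it is enough to find one blow-up at scale $\sigma_j$ which is smooth, of multiplicity one, and invariant in $\xi$. Allard's theorem then shows that the slices through the centers are regular.

Let $F$ be a blow-up at scale $\sigma_j$. The sheets of $\tM_{\tau_j}$ converge to the planes
\[
P_1\times\{0\}\times\R\quad\text{and}\quad P_2\times\{\Gamma\}\times\R,
\]
for some $|\Gamma|\le1$. Let $r$ now denote the distance to the $\xi$-axis. By \eqref{eq:vj} and \eqref{eq:outer}, outside a tube about this axis $F$ consists of two graphs over these planes, of height $O(r^{-1/2})$. Put $\phi=t(t-\Gamma)$. Then $|\phi|\le C(1+r)^{-1/2}$ on $F$. Since $t$ is harmonic on $F$,
\begin{equation}\label{eq:phi}
\Delta_F\phi=2|\nabla^Ft|^2,\qquad\int_{F\cap B_R}|\phi|\le CR^{5/2}\quad(R\ge1).
\end{equation}
After passing to a subsequence, there are two cases.

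\emph{Case 1: $G(\tau_j)/\sigma_j\to0$.} Then $\sigma_j=\rho_j$, and $\Gamma=0$ for every choice of centers. The function $\phi=t^2$ is subharmonic. By \eqref{eq:phi} and the mean value inequality it vanishes. By Lemma~\ref{lem:split}, $F$ is the product of $\R$ with a holomorphic curve in $\C^2$. This curve has mass ratios at most two, so it is algebraic of degree at most two. Its distance to $P_1\cup P_2$ tends to zero at infinity. So it is $\{w_1w_2=c\}$, where the $w_i$ are linear equations for the $P_i$.

If $c\ne0$ for some choice of centers, we are done. Suppose $c=0$ for every choice. Then Allard's theorem extends $v_j$ to $\{r\ge\rho_j/2\}$, with $r^{-1}|v_j|+|\nabla v_j|\to0$ on the added region. This contradicts the definition of $\rho_j$.

\emph{Case 2: $G(\tau_j)\ge c\sigma_j$.} Choose the centers where the gap is attained, so that $\Gamma\neq0$. Testing \eqref{eq:phi} against a cutoff function gives
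\[
\int_{F\cap B_R}|\nabla^Ft|^2\le CR^{1/2}.
\]
For each $k$, the ball $B_R$ contains about $R/k$ disjoint balls of radius $k$ centered on the axis. Letting $R\to\infty$, we find such balls on which the energy of $t$ is arbitrarily small. Hence some sequence of translates of $F$ along the axis converges to a cycle $F'$ on which $dt=0$. By a diagonal argument, $F'$ is also a blow-up at scale $\sigma_j$.

By Lemma~\ref{lem:split}, $F'$ is the product of $\R$ with holomorphic curves lying in levels of $t$. Their total degree is at most two, and both levels $0$ and $\Gamma$ occur. So $F'$ is the sum of two disjoint planes, which is smooth.
\end{proof}

\begin{prop}\label{prop:sep}
Let $f$ and $\pi$ be as in Proposition~\ref{prop:inf}(2). Suppose $\pi$ has a fiber $N$ of type $I_1$ with $G(\tau)>0$ for all large $\tau$. Then $\Bs$ disconnects a connected open subset of $B$, and $f$ is not smooth.
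\end{prop}

\begin{proof}
Let $B'$ be the set of $b$ such that $F_b$ lies over $O$ and has a regular slice whose class in $H_2(O)$ is non-zero. By Allard's theorem $B'$ is open.

Take a small closed disc $T\subset O$, transverse to $N$ at a smooth point. Lift it to a disc $T_j$ at height $t_j\to\infty$, with $x=0$. For large $j$ we have $f(T_j)\subset B'$. Indeed, any sequence of fibers through the discs $T_j$ subconverges to a fiber of $\pi$. We apply Allard's theorem if that fiber is smooth, and Proposition~\ref{prop:slice} if it is $N$. Likewise, the fiber through the point of $\del T_j$ above $y$ is a small graph over $\pi^{-1}(\pi(y))\times S^1$. Fix such a $j$.

On $B'\setminus\Bs$ consider the local system
\[
\mathcal{V}_b=\ker\big(x_*:H_1(F_b,\R)\to\R\big).
\]
It has rank two, because a slice is homologically non-trivial. Along $\del T_j$ it is the first homology of the fibers of $\pi$. So its monodromy there is a Dehn twist, which is not the identity.

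If $\Sigma$ is a regular slice of a smooth fiber $F_b$, then $H_1(\Sigma,\R)\to\mathcal{V}_b$ is onto. Otherwise some class $\alpha\in H^1(F_b,\R)$, independent of $[dx]$, would vanish on $\Sigma$. Then for every $\alpha'\in H^1(F_b,\R)$,
\[
\int_{F_b}dx\wedge\alpha\wedge\alpha'=\pm2\pi\int_\Sigma\alpha\wedge\alpha'=0,
\]
which is impossible on a $3$-torus.

Now let $b_0\in B'$ be arbitrary. Its regular slice persists in a continuous family of smooth surfaces over a small ball $W\ni b_0$. So on $W\setminus\Bs$ the system $\mathcal{V}$ is a quotient of a constant system, and is itself constant.

Suppose that $\Bs$ disconnects no connected open subset of $B'$. Then the direct image of $\mathcal{V}$ is a local system on all of $B'$. Its pullback to the disc $T_j$ is trivial, which contradicts the monodromy along $\del T_j$. This proves the first claim. In particular $\Bs\cap B'$ has topological dimension two \cite[Chapter IV]{HW}.

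For the second claim we recall the argument of Gross \cite{Gr}. Suppose $f$ is smooth. It has rank three on a dense open set, since no fiber contains a $4$-manifold. So functions pulled back from $B$ Poisson commute, and their flows preserve every fiber. The orbit of a point where $f$ has rank at least two has dimension at least two. The singular set of $F_b$ has dimension at most one \cite{Alm}, so the orbit contains a regular point. Hence the support of $F_b$ is smooth along the whole orbit.

A fiber over $B'$ with smooth support has multiplicity one, since it is connected and has a regular slice. It is a torus, since it is a smooth limit of tori. So $\Bs\cap B'$ lies in the image of the set where $f$ has rank at most one. This image has Hausdorff dimension at most one \cite[3.4.3]{Fed}, a contradiction.
\end{proof}

\section{The first non-invariant term of the Tian-Yau metric}\label{sec:asym}

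Let $\kappa\in\Omega^{0,1}(D,T_D\otimes L^{-1})$ be the harmonic representative of the extension class of \eqref{eq:normal}, with the sign fixed below. Contracting with $\Omega_D$ gives a $2$-form $\eta$ with values in $L^{-1}$. Let $A$ be the Chern connection on $L^{-1}$. For an $I$-complex line $P$, write $\eta(P)$ for the value of $\eta$ on an oriented orthonormal basis of $P$. The goal of this section is the following.

\begin{prop}\label{prop:gap}
The form $\eta$ is anti-self-dual, and $d_A\eta=0$. If $\eta(P_1)\ne\eta(P_2)$ at the node of $N$, then $G(\tau)>0$ for all large $\tau$.
\end{prop}

Put $\delta=e^{-s/2}$, the norm function on $L$. The gap will be of order $\delta$, up to powers of $t$. This is far smaller than the error $\cE$ in Theorem~\ref{thm:TY}. To detect it, we construct an approximate moment map whose Hessian is known to the required accuracy.

For a complex function $u$, define the $(1,0)$-vector field $\grad u$ by $\iota_{\grad u}\omega=i\dbar u$, and put $\cD u=\dbar\grad u$. Then $\Delta u=2\operatorname{div}\grad u$, and $\cD u$ is the $(0,2)$ part of the Hessian with one index raised. A subscript $0$ refers to the model.

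We regard sections of $L^{-1}$ as fiberwise linear functions on $L$. More generally, a function of \emph{weight one} is a section $\rho=\rho(s)$ of $L^{-1}$ depending on $s$. If the section is bounded, the function is $O(\delta)$. Let $w$ be a fiber coordinate and $Z=-w\del_w$, so that $Zs=1$. Write a prime for $\del/\del s$, and let $\Box=\dbar^*\dbar\geq0$ act on sections of $L^{-1}$. We have $\omega_0=z\omega_D+z'\,i\del s\wedge\dbar s$. Identifying vectors on $D$ with their horizontal lifts, we get
\[
\grad_0\rho=z^{-1}\grad_D\rho+(\rho'/z')Z .
\]
Taking the divergence, and then $\dbar$, gives
\begin{align}
\tfrac z2\Delta_0\rho&=3s(\rho''-\rho')+2\rho'-\Box\rho,\label{eq:lap}\\
\cD_0\rho&=z^{-1}\dbar_D\grad_D\rho+\dbar s\otimes(z^{-1}\grad_D\rho)'\notag\\
&\qquad+\Big[\dbar_D\Big(\frac{\rho'}{z'}-\frac\rho z\Big)+\Big(\frac{\rho'}{z'}\Big)'\dbar s\Big]\otimes Z.\label{eq:hess}
\end{align}
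In particular, for a section $\psi$ independent of $s$,
\begin{equation}\label{eq:zpsi}
\Delta_0(z\psi)=-2(\Box+1)\psi,\qquad\cD_0(z\psi)=\dbar_D\grad_D\psi .
\end{equation}

\begin{lem}\label{lem:agmon}
Let $u=\cE$ be a real function on the end. Suppose that $\Delta u=\delta\cE$, and that the mean of $u$ over the circles is $\delta\cE$. Then $u=\Im\rho+\delta\cE$, where $\rho$ has weight one and $\Delta_0\rho=\delta\cE$. The sections $\rho$, $s\rho'$ and $s\rho''$ are bounded in every $C^k(D)$.
\end{lem}

\begin{proof}
Subtract the mean and cut off. We may then assume that $u$ has mean zero on each circle and is supported where $t$ is large. In the model $|\del_x|^{-2}=\frac14|ds|^2$. So for any bounded Lipschitz function $\phi(s)$ with $|\phi'|\le1$, integration by parts and Wirtinger's inequality give
\[
\int\Big(\frac14-\phi'^2-Ce^{-ct}\Big)|ds|^2e^{2\phi}u^2\le C\int e^{2\phi}|u\,\Delta u| .
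\]
Take $\phi=\min(s/2-\sigma t,m)$ with $\sigma>0$. The bracket is then at least $\sigma/(4t)$ for large $t$. Let $m\to\infty$ and apply local elliptic estimates. We find that $u$ and its derivatives are $O(\delta e^{\sigma t})$ for every $\sigma>0$.

It follows that $\Delta_0u=\delta\cE$, and this equation splits into Fourier modes. For the part with weights $|k|\ge2$, the constant $\frac14$ improves to $1$. Taking $\phi=\min(s/2+\sigma t,m)$ with $\sigma$ small shows that this part is $\delta\cE$. The remaining part is $\Im\rho$, where by \eqref{eq:lap}
\begin{equation}\label{eq:ode}
3s(\rho''-\rho')+2\rho'=\Box\rho+\cE .
\end{equation}
The section $\rho$ and its derivatives are $O(e^{\sigma t})$.

Put $n=(1+\|\rho\|^2_{L^2(D)})^{1/2}$. Since $\Box\ge0$, we have $3s(n''-n')+2n'\ge-Ce^{-ct}$. Multiply by $s^{-1/3}e^{-s}$ and integrate from $s$ to infinity. This gives $n'\le Ce^{-ct}$, so $n$ is bounded. The same argument applies to $\Box^k\rho$, so $\rho$ is bounded in every $C^k(D)$. The same integration, applied to \eqref{eq:ode} itself, gives $\rho'=O(1/s)$. Then \eqref{eq:ode} gives $\rho''=O(1/s)$.
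\end{proof}

\begin{lem}\label{lem:mu}
The form $\eta$ is anti-self-dual and $d_A$-closed. There is a real function $\mu$ on the end with
\[
\Delta\mu=\delta\cE,\qquad\cD\mu=-\kappa+O(\delta/z).
\]
Each derivative of $\cD\mu$ is bounded by $\delta$ times a power of $t$.
\end{lem}

\begin{proof}
Cover $D$ by small open sets $D_a$. Identify a neighborhood of $D_a$ in $Y$ holomorphically with a neighborhood in $L$, inducing the identity on $D_a$ and on its normal bundle. We can arrange that $\Omega$ corresponds to $\Omega_0$, by replacing one coordinate on $D_a$ by a primitive of $\Omega/\Omega_0$. In the coordinates $(y,\log w)$, these identifications differ from that of Theorem~\ref{thm:TY} by $O(\delta)$, with all derivatives.

Let $Z_a$ be the holomorphic vector field corresponding to $Z$, and put $H_a=Z_a\Phi$. Then $\grad H_a=Z_a$, and $Z_a$ preserves $\Omega$. So the following hold exactly:
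\[
\cD H_a=0,\qquad\Delta H_a=0 .
\]
Moreover $H_a=z+\cE$. The function $\Im H_a$ is a multiple of the derivative of $\Phi$ along the circles of the chart. So it has mean zero on those circles, and mean $\delta\cE$ on the circles of $Q$.

On overlaps, $Z_a-Z_b=V_{ab}+O(\delta^2)$, where $V_{ab}$ is a holomorphic vector field on $L$ of weight one which preserves $\Omega_0$. The projections $v_{ab}$ of the $V_{ab}$ to $D$ are the differences of the local splittings of \eqref{eq:normal}. So they form a cocycle for the extension class. Put $\psi_{ab}=V_{ab}s$, a section of $L^{-1}$. Then
\[
H_a-H_b=z\psi_{ab}+\delta\cE .
\]
The function $z\psi_{ab}=V_{ab}(\frac34s^{4/3})$ is harmonic in the model, with gradient $V_{ab}$. Therefore $(\Box+1)\psi_{ab}=0$ and $\grad_D\psi_{ab}=v_{ab}$.

Choose smooth sections $\psi_a$ with $\psi_a-\psi_b=\psi_{ab}$. The sections $(\Box+1)\psi_a$ agree on overlaps, and $\Box+1$ is invertible on $D$. So we may arrange that $(\Box+1)\psi_a=0$. The tensors $\dbar_D\grad_D\psi_a$ then define a global Dolbeault representative of the extension class, up to sign. With an index lowered, it is the symmetric tensor $\nabla_{\bar j}\nabla_{\bar k}\psi_a$. Since $D$ is Ricci-flat and $L^{-1}$ has curvature $-g_{l\bar j}$,
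\[
g^{l\bar k}\nabla_l\nabla_{\bar j}\nabla_{\bar k}\psi_a=-\nabla_{\bar j}(\Box\psi_a+\psi_a)=0 .
\]
So this representative is harmonic, and we take it to be $\kappa$. Its symmetry says that the $(1,1)$-form $\eta$ is primitive, that is, anti-self-dual. For such a form, $\dbar\eta=\dbar^*\eta=0$ is equivalent to $d_A\eta=0$.

The functions $H_a-z\psi_a$ agree on overlaps up to $\delta\cE$. Patch them with a partition of unity on $D$ to get a function $H$. By \eqref{eq:zpsi},
\[
\Delta H=\delta\cE,\qquad\cD H=-\kappa+\delta\cE .
\]
Lemma~\ref{lem:agmon} applies to $\Im H$ and gives a function $\rho$ of weight one. Put
\[
\mu=\Re(H-\rho)=H-\rho+\delta\cE .
\]
It remains to check that $\cD_0\rho=O(\delta/z)$. In the metric $g_0/z$ we have $|\dbar s|\asymp s^{1/2}$ and $|Z|\asymp s^{-1/2}$. Also $1/z'=3s/z$. So each term of \eqref{eq:hess} is $O(\delta/z)$ by Lemma~\ref{lem:agmon}. The bounds on higher derivatives follow by differentiating \eqref{eq:ode}.
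\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
The submanifold $\tM_\tau$ is minimal and Lagrangian. So for an orthonormal tangent frame $e_k$,
\[
\Delta_{\tM_\tau}\mu=\tfrac12\Delta\mu+2\Re\sum_kg(\cD\mu(e_k),e_k)=-\Re\eta(TN)+O(\delta/z).
\]
In the last step we used that $\kappa$ is horizontal, and that its trace in an oriented orthonormal frame of $TN$ is $\eta(TN)$.

Parametrize $\tM_\tau$ by the pullback of $Q$ to the normalization $S^2$. Trivialize this flat bundle, with angle $x$. Then $\eta(TN)=\delta\,h(y)e^{-ix}$ for a smooth function $h$ on $S^2$. The induced metric is $z(g_N+\epsilon^2dx^2)+\cE$. By the estimate for $\Delta^{-1}$ in the proof of Proposition~\ref{prop:lift}, $d\mu$ and its first derivatives on $\tM_\tau$ are bounded by $\delta$ times a power of $\tau$. So we may replace the induced metric by the model one, and obtain
\[
(\epsilon^2\Delta_N+\del_x^2)\mu=-z\epsilon^2\delta\big(\Re(he^{-ix})+o(1)\big).
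\]
The Fourier coefficient $\hat\mu(y)=\frac1\pi\int\mu e^{ix}dx$ satisfies
\[
(1-\epsilon^2\Delta_N)\hat\mu=z\epsilon^2\delta\,(h+o(1)).
\]
Since $\epsilon\to0$, the maximum principle gives $\hat\mu=z\epsilon^2\delta(h+o(1))$ uniformly.

Let $p_1,p_2\in S^2$ be the preimages of the node, and identify the circles over them with $Q_p$. We have shown that the first Fourier mode of $\mu$ on the circle over $p_i$ is $z\epsilon^2(\Re\eta(P_i)+o(\delta))$.

Suppose $G(\tau)=0$. For every $q\in Q_p$ there are then points within $O(e^{-c\tau})$ of $(p_1,q)$ and $(p_2,q)$ which have the same image in $X$. By the bound on $d\mu$,
\[
\mu(p_1,q)-\mu(p_2,q)=O(\delta e^{-c\tau/2}).
\]
If this happens for arbitrarily large $\tau$, then $\eta(P_1)=\eta(P_2)$.
\end{proof}

\section{Harmonic forms on collapsing $K3$ surfaces}\label{sec:K3}

Let $(S,\Omega_I)$ be an elliptic $K3$ surface with fiber class $\gamma$ and $24$ fibers of type $I_1$. Let $A$ be a unitary connection on a line bundle over $S$, with curvature $i\Re\Omega_I$. Let $\mathcal{K}$ be the connected manifold of K\"ahler classes $k$ with $k^2=[\Re\Omega_I]^2$, and let $g_k$ be the Ricci-flat metric in $k$. We consider $2$-forms with values in the line bundle such that
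\begin{equation}\label{eq:sys}
*\eta=-\eta,\qquad d_A\eta=0,\qquad\eta(P_1)=\eta(P_2)\ \text{at all $24$ nodes}.
\end{equation}

\begin{prop}\label{prop:inj}
For $k$ outside a proper real analytic subset of $\mathcal{K}$, the only solution of \eqref{eq:sys} is zero.
\end{prop}

We will prove this first when the fiber area $a=k\cdot\gamma$ is small. Let us recall what we need from Gross-Wilson \cite[Sections 3--5]{GW}. They construct a metric in the class $k$ by gluing. Away from fixed discs about the singular values it is semi-flat, up to exponentially small terms, with curvature $O(a)$. Over each of these discs it is the Ooguri-Vafa metric
\begin{gather*}
V|du|^2+V^{-1}\theta_0^2,\qquad d\theta_0=*dV,\qquad u_3\in\R/a\Z,\\
\Re\Omega_I=du_1\wedge\theta_0+Vdu_2\wedge du_3 .
\end{gather*}
Here the fibration is $u_1+iu_2$, and the node is at $u=0$. Put $\varrho=|u_1+iu_2|$ and $T=\frac1{2\pi a}\log\frac1a$, and take $|u_3|\le a/2$. The harmonic function $V$ satisfies
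\begin{equation}\label{eq:V}
V=\frac{1}{2\pi a}\log\frac1\varrho+O(a^{-1})\ \ (\varrho\ge a),\qquad V=\frac1{4\pi|u|}+T+O(a^{-1})\ \ (\varrho\le2a).
\end{equation}
Gross and Wilson prove that $g_k$ is uniformly equivalent to the glued metric, and that the potential relating the two is $O(e^{-c/a})$. The geometry of the glued metric is bounded by powers of $1/a$. So the Evans-Krylov and Schauder estimates show that the two metrics are exponentially close with all derivatives.

\begin{lem}\label{lem:landau}
Let $A$ be a unitary connection on a line bundle over flat $\R^4$ whose curvature is constant, self-dual and non-zero. Then every bounded $d_A$-closed anti-self-dual form vanishes.
\end{lem}

\begin{proof}
Self-dual curvature does not enter the Weitzenb\"ock formula on anti-self-dual forms. So each component $\phi$ satisfies $\nabla_A^*\nabla_A\phi=0$. The commutators of the covariant derivatives give $\int|\nabla_A\psi|^2\ge c\int|\psi|^2$ for all $\psi$, with $c>0$. Take $\psi=e^{-\sigma|x|}\phi$. The equation gives $\int|\nabla_A\psi|^2=\sigma^2\int|\psi|^2$, so $\psi=0$ when $\sigma^2<c$.
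\end{proof}

\begin{lem}\label{lem:TN}
Consider the Taub-NUT space $V=1+\frac1{4\pi|u|}$. Let $\eta$ be a closed anti-self-dual form on it with $|\eta|\le C(1+|u|)^{-1/2}$. Let $P_1,P_2$ be the tangent planes at the origin of the two components of $\{u_1=u_2=0\}$. If $\eta(P_1)=\eta(P_2)$, then $\eta=0$.
\end{lem}

\begin{proof}
Let $W$ be the Killing field dual to $V^{-1}\theta_0$; it is bounded. Decompose $\eta$ under the circle action. A component $\eta_m$ of non-zero weight is a constant multiple of $d\iota_W\eta_m$. By anti-self-duality and Stokes' theorem,
\[
\int_{B_R}|\eta_m|^2\le C\int_{\del B_R}|\eta_m|^2 .
\]
So the left side grows exponentially unless it vanishes. Hence $\eta_m=0$, and $\eta$ is invariant.

Now $\iota_W\eta$ is closed, so $\eta=d\phi\wedge\theta_0-V*d\phi$ for a smooth invariant function $\phi=O(1+|u|^{1/2})$. The equation $d\eta=0$ says that $V\phi$ is harmonic on $\R^3\setminus\{0\}$. By the growth bounds at zero and infinity, $V\phi$ is a combination of $1$ and $V$. So $\eta$ is a multiple of $d(V^{-1}\theta_0)=dW^\flat$. The field $W$ rotates the complex lines $P_1$ and $P_2$ with opposite non-zero speeds. Thus $dW^\flat(P_1)=-dW^\flat(P_2)\ne0$, and the multiple is zero.
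\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inj}]
By the implicit function theorem, $g_k$ depends real analytically on $k$ in any H\"older space. Consider the operators
\[
\mathcal{T}_k\eta=\Big(d_A\eta,\ d_A^*\eta,\ \eta+*\eta,\ \big(\eta(P_1)-\eta(P_2)\big)_{\rm nodes}\Big)
\]
on the Sobolev space $W^{4,2}$ of $2$-forms. They form an analytic family with closed range and finite-dimensional kernel. So $\mathcal{T}_k^*\mathcal{T}_k$ is an analytic Fredholm family of index zero. The set where $\mathcal{T}_k$ has a kernel is therefore real analytic, and it is enough to find one $k$ outside it.

Normalizing the classes $k+j\gamma$ gives a sequence in $\mathcal{K}$ with $a\to0$. Suppose that each member has a solution $\eta_j\ne0$. In the Ooguri-Vafa regions put
\[
R=T^{1/2}|u|+T^{-1/2},\qquad\hat R=\min(R,1),
\]
and put $R=\infty$, $\hat R=1$ elsewhere. Let $\hat R^{1/2}|\eta_j|$ attain its maximum at $q_j$. After passing to a subsequence there are three cases. In each, we normalize $\eta_j$ to have norm one at $q_j$ in the metric being used.

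\emph{Case 1: $R(q_j)\to\infty$.} By \eqref{eq:V}, on $\{R\ge1\}$ the Ooguri-Vafa curvature is
\[
O\Big(\frac{a}{\varrho^2\log^2\varrho}\Big)=O\Big(\frac1{\log(1/a)}\Big).
\]
Any ball of fixed radius about $q_j$ eventually lies in $\{R\ge1\}$. Pull back by the exponential map at $q_j$. In the limit we get a bounded non-zero solution on $\R^4$, contradicting Lemma~\ref{lem:landau}.

\emph{Case 2: $R(q_j)$ is bounded and $T|u(q_j)|\to\infty$.} Put $r_j=|u(q_j)|$ and $V_j=V(q_j)$. By \eqref{eq:V}, $V_j\asymp T$. Unwrap $u_3$, divide $u$ by $r_j$, and divide the metric by $r_j^2V_j\asymp R(q_j)^2$. We may assume that $r_j^2V_j\to b\ge0$. We may also assume that the poles of $V$ converge to a closed subset $\mathcal{P}$ of the $u_3$-axis. By \eqref{eq:V}, $V/V_j\to1$ in $L^1_{\rm loc}(\R^3)$, and smoothly away from $\mathcal{P}$. The circle fibers have length comparable to $1/(r_jV_j)\to0$.

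The preimage of a ball about the origin is simply connected, even after the poles are removed. So over it, in the original coordinates, there is a gauge in which
\[
A=i(u_1\theta_0+\lambda),\qquad d\lambda=Vdu_2\wedge du_3-u_1*dV .
\]
The right side of the second equation is closed across the poles, since $u_1$ vanishes there. After rescaling, it converges to $b\,du_2\wedge du_3$ as a current, and smoothly away from $\mathcal{P}$. We can choose $\lambda$ converging to $b\,u_2du_3$ in the same sense.

Write $\eta_j$ in this gauge, and in the anti-self-dual frame given by $du_1\wedge\theta_0-Vdu_2\wedge du_3$ and its cyclic permutations, normalized. By elliptic estimates on local covers, the components converge to functions on $\R^3\setminus\mathcal{P}$. They define a non-zero anti-self-dual form $\eta$ on $(\R^3\setminus\mathcal{P})\times\R$. It is closed for the connection $ib(u_1du_0+u_2du_3)$, where $u_0$ is the coordinate on $\R$. It satisfies
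\[
|\eta|\le C\operatorname{dist}(\cdot,\mathcal{P})^{-1/2}+Cb^{1/4}.
\]
As in Lemma~\ref{lem:decay}, $\eta$ extends smoothly to $\R^4$, and it is bounded by interior estimates. If $b>0$, this contradicts Lemma~\ref{lem:landau}. If $b=0$, the components are bounded harmonic functions which tend to zero far from the axis. This is again a contradiction.

\emph{Case 3: $T|u(q_j)|$ is bounded.} Multiply $u$ and the metric by $T$. By \eqref{eq:V} the limit is the Taub-NUT space, and $A$ converges to the trivial connection. The limit of $\eta_j$ is non-zero and satisfies the hypotheses of Lemma~\ref{lem:TN}. This is a contradiction.
\end{proof}

We now return to polarized $K3$ surfaces. Fix the class $h=[\omega_D]=2\pi c_1(L)$ in the real $K3$ lattice. The period domain consists of the lines spanned by vectors $\Omega_D\in\Lambda\otimes\C$ with $\Omega_D^2=0$ and $\Omega_D\cdot\overline\Omega_D>0$. For a non-zero isotropic $\gamma\in\Lambda$ we have $\Omega_D\cdot\gamma\ne0$, because the complement of a positive $3$-plane is negative definite.

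\begin{cor}\label{cor:gen}
Outside a set of measure zero in the period domain, the following holds for every primitive isotropic $\gamma\in\Lambda$. Choose the phase so that $\Omega_D\cdot\gamma>0$. Then $NS(D,I)=\Z\gamma$, the elliptic fibration of $(D,I)$ has $24$ fibers of type $I_1$, and \eqref{eq:sys} has no non-zero solution with values in $L^{-1}$.
\end{cor}

\begin{proof}
There are countably many $\gamma$, so we may fix one. Write the normalized period as $k+iy$. The map $k+iy\mapsto y$ fibers the period domain over
\[
\mathcal{Y}=\{y\in\langle h,\gamma\rangle^\perp_\R:y^2=h^2\}.
\]
The fiber over $y$ is $\{k\perp h,y:\ k^2=h^2,\ k\cdot\gamma>0\}$. The surface $(D,I)$ has period $h-iy$ and K\"ahler class $k$.

An integral class orthogonal to $h$ and to an open subset of $\mathcal{Y}$ is a multiple of $\gamma$. So for almost every $y$ the N\'eron-Severi group is $\Z\gamma$. For such $y$ there are no $(-2)$-classes, and the K\"ahler cone is the positive cone. By the Torelli theorem, the fiber over $y$ is then the set $\mathcal{K}$ of a single elliptic $K3$ surface $S_y$.

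Elliptic $K3$ surfaces with $24$ nodal fibers are dense among all elliptic $K3$ surfaces \cite[Chapter I]{FM}. So in the local deformation space of $(S_y,\gamma)$, the others form a proper complex analytic subset. This space has the coordinate $h-iy$ with $y$ complex, and $\mathcal{Y}$ is its set of real points. Thus $\mathcal{Y}$ meets the subset in measure zero, and almost every $S_y$ has $24$ nodal fibers.

The connection on $L^{-1}$ has curvature $i\Re\Omega_I$. Since $S_y$ is simply connected, this determines it up to isomorphism, independently of $k$. The result follows from Proposition~\ref{prop:inj} and Fubini's theorem.
\end{proof}

\section{Applications to the SYZ conjecture}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Normalize the phase of $f$ to be zero. Proposition~\ref{prop:inf}(1) gives an isotropic class $\gamma\in\Lambda$ with $\Omega_D\cdot\gamma>0$. Apply Corollary~\ref{cor:gen} to the primitive class on this ray. Then $NS(D,I)$ has rank one, so Proposition~\ref{prop:inf}(2) applies, and $\pi$ has $24$ nodal fibers.

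Since \eqref{eq:normal} does not split, the form $\eta$ of Section~\ref{sec:asym} is non-zero. It is anti-self-dual and $d_A$-closed. So by Corollary~\ref{cor:gen}, $\eta(P_1)\ne\eta(P_2)$ at some node. By Proposition~\ref{prop:gap} the corresponding gap is positive at all large heights. Proposition~\ref{prop:sep} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:P3}]
A splitting of \eqref{eq:normal} would give a non-zero section of $T_{\PP^3}(-4)|_D$. There is none, by the Euler sequence and the vanishing of $H^0(\mathcal{O}_D(-3))$ and $H^1(\mathcal{O}_D(-4))$. The period map on smooth quartics is a submersion, so almost every quartic is generic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quintic}]
Sun and Zhang \cite[Theorem 1.1]{SZ} prove that, after rescaling by constants, the Ricci-flat metrics of $X_\lambda$ converge on the component $\{x_0=0\}$ to a Tian-Yau metric on $X=\PP^3\setminus D$. Their proof compares K\"ahler potentials, so by elliptic regularity the convergence is smooth on compact subsets of $X$. The forms $\Omega_\lambda$ converge to a multiple of $\Omega$. So after this rescaling, the fibers in the statement have bounded volume.

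Suppose the corollary fails for fibrations $f_j$ of $X_{\lambda_j}$, with $\lambda_j\to0$. Put $t_j=j^2$. After passing to a subsequence, the Calabi-Yau structure $(\omega_j,\Omega_j)$ of $X_{\lambda_j}$ differs from $(\omega,\Omega)$ on $\{|t-t_j|\le j\}$ by at most $e^{-j^5}$ in $C^j$. This error is much smaller than $\delta^2$.

The proofs of Propositions~\ref{prop:inf}, \ref{prop:slice}, \ref{prop:sep} and \ref{prop:gap} use only fibers in slabs of bounded width about the heights $t_j$, one $j$ at a time. An error of this size does not affect any of their estimates, and we keep the function $\mu$ of Lemma~\ref{lem:mu}. Two points need to be checked.

First, the class of the fibers in $H_3(Q,\R)$ could depend on $j$. It is integral and bounded, so it is constant along a subsequence. The phase of $f_j$ is the argument of the period of $\Omega_j$ on this class. So it differs from a constant by $O(\delta^2)$, and we rotate $\Omega_j$ to make it zero.

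Second, the construction of $\tM_\tau$ requires $\omega_j$ and $\Im\Omega_j$ to be exact near $M_\tau$. For $\omega_j$ this holds because $H^2(X,\R)=0$. For $\Im\Omega_j$ it holds because $M_\tau$ is homologous to the fibers.

So the proof of Theorem~\ref{thm:B} applies to $f_j$ for large $j$, which is a contradiction.
\end{proof}

\begin{thebibliography}{HSVZ2}

\bibitem[Alm]{Alm} F. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[Au1]{Au1} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[Au2]{Au2} D. Auroux, \emph{Special Lagrangian fibrations, wall-crossing, and mirror symmetry}, arXiv:0902.1595.

\bibitem[ChL]{ChL} S.-K. Chiu and Y.-S. Lin, \emph{Special Lagrangian submanifolds in K3-fibered Calabi-Yau 3-folds}, arXiv:2410.17662.

\bibitem[CJL]{CJL} T. C. Collins, A. Jacob and Y.-S. Lin, \emph{Special Lagrangian submanifolds of log Calabi-Yau manifolds}, Duke Math. J. 170 (2021).

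\bibitem[CJL2]{CJL2} T. C. Collins, A. Jacob and Y.-S. Lin, \emph{The SYZ mirror symmetry conjecture for del Pezzo surfaces and rational elliptic surfaces}, arXiv:2012.05416.

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[FM]{FM} R. Friedman and J. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[Gr]{Gr} M. Gross, \emph{Special Lagrangian fibrations II: Geometry}, arXiv:math/9809072.

\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000), 475--546.

\bibitem[HHN]{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi-Yau manifolds}, J. Differential Geom. 101 (2015).

\bibitem[He]{He} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem[HSVZ1]{HSVZ1} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).

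\bibitem[HSVZ2]{HSVZ2} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, arXiv:2111.09287.

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton Univ. Press, 1941.

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem[Jo]{Jo} D. Joyce, \emph{Singularities of special Lagrangian fibrations and the SYZ conjecture}, Comm. Anal. Geom. 11 (2003).

\bibitem[KL]{KL} A. Kovalev and N.-H. Lee, \emph{K3 surfaces with non-symplectic involution and compact irreducible $G_2$-manifolds}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

\bibitem[Li]{Li} Y. Li, \emph{Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family}, Acta Math. 229 (2022).

\bibitem[McL]{McL} R. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).

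\bibitem[SS]{SS} N. Sheridan and I. Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Si]{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[SYZ]{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).

\bibitem[SZ]{SZ} S. Sun and R. Zhang, \emph{Complex structure degenerations and collapsing of Calabi-Yau metrics}, arXiv:1906.03368.

\bibitem[TY]{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature I}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Yu]{Yu} H. Yuan, \emph{An exact K\"ahler form on $(\C^*)^2$ without a global SYZ fibration}, arXiv:2611.10532.

\bibitem[Zh]{Zh} Y. Zhang, \emph{Collapsing of Calabi-Yau manifolds and special Lagrangian submanifolds}, Univ. Iagel. Acta Math. 54 (2017), 53--78.

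\end{thebibliography}

\end{document}
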